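\documentclass[12pt]{article}
\usepackage{amsmath, amsfonts, amssymb, amsthm}

\newcommand{\eps}{\varepsilon}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\renewenvironment{proof}[1][] {\smallskip \noindent {\bf Proof#1:} }{\hspace*{\fill}$\square$\medskip\par}
\def\P{\mathbb{P}}\def\E{\mathbb{E}}\def\R{\mathbb{R}}\def\d{\mathrm{d}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\osc}{\operatorname{osc}}

\begin{document}
\title{On the Final Position of a Particle\\ Surviving among Moving Traps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the asymptotic law of the position at time $t$ of a Brownian particle on the line that is conditioned to avoid a Poisson system of Brownian traps up to that time. The law is Gaussian, and its variance is an explicit multiple of $\sqrt t\,\log t$. This proves the fluctuation exponent $1/4$ predicted in \cite{bmb} and \cite{abb}, and it shows that the predicted power law needs a logarithmic correction. We also obtain an invariance principle in logarithmic time.
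\end{abstract}

\section{Introduction}

The subject of this article is the one-dimensional trapping reaction. Traps start from the points of a Poisson process on $\R$ with intensity $\nu>0$ and move as independent standard Brownian motions. A particle starts at the origin and follows an independent Brownian motion $X$ with $\E X(s)^2=\kappa s$, $\kappa>0$. It is killed when a trap comes within a fixed distance $\varrho\ge0$. We denote by $\mu_t$ the law of $(X(s))_{s\le t}$ given survival up to time $t$, averaged over the traps, and by $\E_t$ the corresponding expectation. The problem is to find the behavior of
\begin{equation}
\E_t\, X(t)^2, \label{e:msd}
\end{equation}
when $t\to\infty$.

Our aims are
\begin{itemize}
\item to find the strong asymptotics of (\ref{e:msd}) for all values of the parameters;
\item to prove a central limit theorem for $X(t)$ under $\mu_t$; and
\item to describe on which time scales the final displacement is produced.
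\end{itemize}

The survival probability is well understood to leading order: its logarithm is equivalent to $-\nu\sqrt{8t/\pi}$, cf.\ \cite{brayblythe}, \cite{dgrs}, and \cite{psss}. Much less is known about the surviving paths. The survey \cite{survey} gives an account of the subject, and \cite{ads24} contains an invariance principle for the lattice model in dimensions $d\ge6$.

The question about (\ref{e:msd}) goes back to the simulations of Mehra and Grassberger \cite{mg}, which indicated that $X(t)$ is of order $t^\phi$ with $\phi$ between $0.25$ and $0.3$. Bray, Majumdar, and Blythe \cite{bmb} and Anton, Blythe, and Bray \cite{abb} replaced the effective energy of the particle by a quadratic approximation and predicted that (\ref{e:msd}) is proportional to $\sqrt t$, so that $\phi=1/4$. The rigorous literature deals with the maximal displacement $\max_{s\le t}|X(s)|$. For random walks, Athreya, Drewitz, and Sun \cite{ads} placed it between $ct^{1/3}$ and $t^{11/24+\eps}$. For the present model, \"Oz \cite{oz} lowered the second exponent to $5/11$. To our knowledge, this is also the best published upper bound for $X(t)$. Since the maximal displacement is at least of order $t^{1/3}$, no bound for it can give the exponent $1/4$.

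Our starting point resembles the device that Aurzada and Lifshits \cite{al} applied to the small deviations of iterated processes. They condition on one of two independent processes and integrate out the other one. As a continuous path sweeps out an interval, what remains is a Laplace transform of the length of that interval, and this combines well with inequalities for symmetric convex sets. The corresponding formula for traps is known, cf.\ \cite{dgrs}, \cite{oz}. We use it to study the tilted measure rather than its total mass. The length of the range is a convex function of the path, so $\mu_t$ is log-concave, and our work consists in estimating the second derivative of the mean range.

Some further ideas are borrowed. Sellke \cite{sellke} used the Gaussian correlation inequality to confine self-interacting Brownian paths. Magazinov and Peled \cite{mp} obtained concentration from convexity that holds only on a set of large probability. Central limit theorems based on the Hessian of a convex energy are familiar from gradient fields \cite{ns}. The form $H_0$ below is the quadratic approximation of \cite{bmb} and \cite{abb}.

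The results are stated in Section~\ref{sec:results}, together with the auxiliary statements from which they are derived in Section~\ref{sec:proofs}. Section~\ref{sec:conv} contains the lower bounds for the convexity of the mean range, and Section~\ref{sec:lin} justifies the quadratic approximation. Some questions that remain open are listed in Section~\ref{sec:remarks}.

\section{Main results} \label{sec:results}

We first fix the notation. Throughout, $t$ is large, and $c,C$ are positive constants that may depend on $\nu$ and $\kappa$. Let $\Omega$ be the space of continuous functions on $[0,t]$ vanishing at $0$, with the supremum norm. Let $\HH\subset\Omega$ consist of the absolutely continuous $g$ with $\|\dot g\|^2:=\int_0^t\dot g^2<\infty$. We write $\osc_J x:=\max_J x-\min_J x$ and omit $J$ if $J=[0,t]$. For $x\in\Omega$ let
$$
\bar x(s):=\frac1s\int_0^s x(u)\,\d u,\qquad x^*(s):=x(t)-x(t-s).
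$$
The numbers $2^{-i}t$, $i=0,1,\ldots$, are called \emph{dyadic}. Finally, we set
$$
\gamma:=4\sqrt{2/\pi}\,\log 2,\qquad \sigma_t^2:=\frac{\sqrt t\,\log t}{2\nu\gamma}.
$$

\begin{thm} \label{thm:main}
For all $\nu,\kappa>0$ and $\varrho\ge0$,
$$
\E_t\,X(t)^2\sim\sigma_t^2=\frac{\sqrt{\pi/2}}{8\nu\log2}\ \sqrt t\,\log t,\qquad t\to\infty.
$$
Under $\mu_t$, the variable $X(t)/\sigma_t$ converges in law, and with all moments, to a standard normal variable.
\end{thm}

\begin{rem}
Suppose that the particle and the traps have diffusion constants $D_A$ and $D_B$, i.e.\ variances $2D_As$ and $2D_Bs$. A change of time turns the result into
$$
\E_t\,X(t)^2\sim\frac{\sqrt{\pi D_Bt}}{8\nu}\,\log_2t .
$$
The diffusion constant of the particle does not enter.
\end{rem}

The second theorem explains the logarithm. The displacement is accumulated in equal parts on all time scales between $\sqrt t$ and $t$, measured from either end of the time interval. For $0\le\alpha\le1$ let
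$$
Z_t(\alpha):=\bar X(t^\alpha)/\sigma_t,\qquad Z_t^*(\alpha):=\overline{X^*}(t^\alpha)/\sigma_t .
$$

\begin{thm} \label{thm:func}
Under $\mu_t$, the pair $(Z_t,Z^*_t)$ converges in law in $C[0,1]^2$ to
$$
\left(W\big((\alpha-\tfrac12)_+\big),\ W'\big((\alpha-\tfrac12)_+\big)\right)_{0\le\alpha\le1},
$$
where $W$ and $W'$ are independent standard Brownian motions.
\end{thm}

We now describe the reduction to the range. Let $Y$ be a standard Brownian motion. Given $X=x$, the number of traps that reach the particle is a Poisson variable. Since $Y-x$ is continuous, its mean is $\nu(2\varrho+\E\osc(Y-x))$. With $m(x):=\E\max(Y+x)$ and the symmetry of $Y$ we get
\begin{equation}
\mu_t(\d x)=\frac{e^{-\nu\Phi(x)}\,\P(X\in\d x)}{\E e^{-\nu\Phi(X)}},\qquad
\Phi(x):=m(x)+m(-x)-2m(0). \label{e:gibbs}
\end{equation}
The function $\Phi$ is even, convex, and Lipschitz, and $0\le\Phi(x)\le\osc x$. Moreover, $\Phi(x^*)=\Phi(x)$, so $\mu_t$ is invariant under $x\mapsto x^*$.

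For every $x\in\Omega$, the process $Y+x$ almost surely has a unique maximum point $\tau_x$. Indeed, the difference of its maxima over two disjoint closed intervals contains an independent Gaussian increment. Hence the derivative of $m$ in the direction $g$ is $\partial_gm(x)=\E g(\tau_x)$, and it is continuous in $x$. By the Cameron--Martin formula, $m$ is smooth along finite-dimensional subspaces of $\HH$, and
\begin{equation}
H_x(f,g):=\partial_f\partial_gm(x)=\E\left[g(\tau_x)\int_0^t\dot f\,\d Y\right],\qquad f,g\in\HH. \label{e:hess}
\end{equation}
This form is symmetric and non-negative. We also use (\ref{e:hess}) to define $H_x(f,g)$ for $g\in\Omega$. The Hessian of the total energy is
$$
\cH_x(g):=\kappa^{-1}\|\dot g\|^2+\nu H_x(g,g)+\nu H_{-x}(g,g).
$$

We estimate it on the open, convex, symmetric sets
$$
G_r:=\left\{x\in\Omega:\ \osc_{[0,u]}x<\psi_r(u)\text{ for all }u\le t\right\},\qquad
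\psi_r(u):=r\,(1\vee u/r^2)^{1/5}.
$$
These sets carry most of the mass as soon as $r$ is a large multiple of $t^{1/4}$.

\begin{prop} \label{prop:conf}
For $0<r\le\sqrt t/2$ we have $\mu_t(G_r^c)\le C\exp(-c\,r\,t^{-1/4})$.
\end{prop}

On $G_r$, the Hessian controls the quantities $V_\ell(g):=\ell^{-1}\int_0^\ell(g(u)-\bar g(\ell))^2\,\d u$ on all scales at once.

\begin{prop} \label{prop:poinc}
For $t^{1/4}\le r\le\sqrt t/2$, $x\in G_r$, and $g\in\HH$,
$$
V(g):=\sum_{\ell\ \mathrm{dyadic}}V_\ell(g)\le Cr^2\,\cH_x(g).
$$
\end{prop}

These two facts give the upper bound of order $\sqrt t\log t$. For the exact asymptotics we need to know that $H_x$ may be replaced by $H_0$ when one of its arguments varies slowly. We write $a\lessapprox b$ if $a\le C(\log t)^C\,b$.

\begin{prop} \label{prop:lin}
Fix $0<\delta<1/4$, and let $r=t^{1/4}\log^2t$ and $t^{1/2+\delta}\le s\le t^{1-\delta}$. Let $f\in\HH$ be constant on $[s,t]$, with $\|\dot f\|\le2s^{-1/2}$. Then, uniformly in $s$, $f$, $x\in G_r$, and $g\in\HH$,
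$$
|H_x(f,g)-H_0(f,g)|\lessapprox t^{-1/4-\delta/60}\,\cH_x(g)^{1/2}.
$$
\end{prop}

Finally, $H_0$ is a convolution in the logarithmic time $\theta(s):=\log\frac{s}{t-s}$. Put
$$
q(z):=\frac{\arcsin(e^{-|z|/2})}{2\pi\log2},\qquad
A_sx:=\int_0^tx(u)\,q(\theta(u)-\theta(s))\,\d\theta(u).
$$
Since $\int_0^1y^{-1}\arcsin y\,\d y=\frac\pi2\log2$, the function $q$ is a probability density. Thus $A_sx$ is a weighted average of $x$.

\begin{lem} \label{lem:kernel}
Let $0<s_1<s_2<t$, and let $f\in\HH$ be given by $\dot f=\dot\theta\,\ind_{[s_1,s_2]}$. Then
$$
H_0(f,x)=\frac{\gamma}{\sqrt t}\,(A_{s_2}x-A_{s_1}x),\qquad x\in\Omega .
$$
\end{lem}

\section{Proofs of the main results} \label{sec:proofs}

We shall use the following four known inequalities.
\begin{itemize}
\item[(GC)] The Gaussian correlation inequality \cite{royen}: $\P(X\in K\cap K')\ge\P(X\in K)\,\P(X\in K')$ for symmetric convex Borel sets $K,K'\subseteq\Omega$. By integration over level sets, for every even, convex, continuous $\Psi\ge0$,
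$$
\E[e^{-\Psi(X)};X\in K\cap K']\ge\P(X\in K)\,\E[e^{-\Psi(X)};X\in K'].
$$
\item[(PL)] The Pr\'ekopa--Leindler inequality for Gaussian measures, cf.\ \cite{borell}: if non-negative Borel functions satisfy $F(\frac{x+y}2)^2\ge F_0(x)F_1(y)$ for all $x,y\in\Omega$, then $(\E F(X))^2\ge\E F_0(X)\,\E F_1(X)$.
\item[(M)] Borell's moment inequality \cite{borell}: since $\mu_t$ is log-concave, every continuous linear functional $L$ satisfies $\E_t|L|^p\le C_p(\E_tL^2)^{p/2}$, with $C_p$ depending only on $p$.
\item[(BL)] The Brascamp--Lieb inequality \cite{bl}: for a probability density proportional to $e^{-U}$ on an open convex subset of $\R^n$, with $U$ smooth and $\nabla^2U>0$, the variance of a smooth square integrable function $R$ is at most the mean of $\langle(\nabla^2U)^{-1}\nabla R,\nabla R\rangle$.
\end{itemize}

\begin{lem} \label{lem:bl}
Let $G\subseteq\Omega$ be open, convex, and symmetric. Let $R:\Omega\to\R$ be odd, continuous, of at most linear growth, and smooth on finite-dimensional subspaces of $\HH$. If $(\partial_gR(x))^2\le v\,\cH_x(g)$ for all $x\in G\cap\HH$ and $g\in\HH$, then $\E_t[R^2;G]\le v$. If, in addition, $R$ is linear and $\mu_t(G^c)\le1/(4C_4)$, then $\E_tR^2\le2v$.
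\end{lem}

\begin{proof}
Let $X_n$ be the polygonal interpolation of $X$ with $n$ equal steps. Its density is proportional to $\exp(-\|\dot x\|^2/(2\kappa))$. After multiplication by $e^{-\nu\Phi}\ind_G$ the Hessian of the energy is $\cH_x$, and $R$ has mean zero by symmetry. So (BL) gives
$$
\E\left[R(X_n)^2e^{-\nu\Phi(X_n)};X_n\in G\right]\le v\,\E e^{-\nu\Phi(X_n)}.
$$
As $X_n\to X$ uniformly and $G$ is open, the first claim follows from Fatou's lemma. For linear $R$, (M) gives $\E_t[R^2;G^c]\le(C_4\,\mu_t(G^c))^{1/2}\E_tR^2\le\frac12\E_tR^2$.
\end{proof}

\begin{lem} \label{lem:var}
For $0<u<v\le t$ and $0<s\le t/2$,
$$
\E_t\bar X(v)^2\le\kappa v,\quad
\E_t(\bar X(v)-\bar X(u))^2\le C\sqrt t\,\log\frac vu,\quad
\E_t(A_sX-\bar X(s))^2\le C\sqrt t .
$$
\end{lem}

\begin{proof}
The first bound is Lemma~\ref{lem:bl} with $G=\Omega$, because $\bar g(v)^2\le v\|\dot g\|^2$.

If $\ell/2\le u<v\le\ell$, then $V_v(g)\le2V_\ell(g)$, and therefore
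$$
|\bar g(v)-\bar g(u)|=\frac1u\left|\int_u^v(g-\bar g(v))\right|\le C\left(V_\ell(g)\log\frac vu\right)^{1/2}.
$$
For general $u<v$ we cut $[u,v]$ at the dyadic points and use the Cauchy--Schwarz inequality. This yields
\begin{equation}
(\bar g(v)-\bar g(u))^2\le C\,V(g)\log(v/u). \label{e:means}
\end{equation}

Next, let $\ell\le t/2$ be dyadic. Consider either $J=[\ell/2,\ell]$ and $w=|\log(\ell/s)|$, or $J=[t-\ell,t-\ell/2]$ and $w=\log(t/\ell)+\log(t/s)$. In both cases the weight defining $A_s$ has a Lebesgue density of at most $C\ell^{-1}e^{-w/2}$ on $J$. By (\ref{e:means}), applied to $g$ and $g^*$,
$$
\frac1\ell\int_J|g-\bar g(s)|\le C(1+w)\,(V(g)+V(g^*))^{1/2}.
$$
Summation over all these $J$ gives
\begin{equation}
(A_sg-\bar g(s))^2\le C\,(V(g)+V(g^*)). \label{e:As}
\end{equation}

Now let $G=\{x:x\in G_r,\ x^*\in G_r\}$ with $r=\lambda t^{1/4}$. By Proposition~\ref{prop:conf} we can fix $\lambda\geq 1$ such that $\mu_t(G^c)\le1/(4C_4)$. Since $\cH_{x^*}(g^*)=\cH_x(g)$, Proposition~\ref{prop:poinc} shows that $V(g)+V(g^*)\le C\sqrt t\,\cH_x(g)$ for $x\in G$. It remains to combine (\ref{e:means}) and (\ref{e:As}) with Lemma~\ref{lem:bl}.
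\end{proof}

We can now prove the invariance principle.

\begin{proof}[ of Theorem~\ref{thm:func}]
By Lemma~\ref{lem:var} and (M), we have $\E_t(Z_t(\alpha)-Z_t(\alpha'))^4\le C(\alpha-\alpha')^2$, and $\E_tZ_t(\alpha)^2\to0$ for $\alpha\le1/2$. The same holds for $Z_t^*$. Thus the pair is tight, and every limit vanishes on $[0,1/2]$. By continuity, it suffices to identify the increments inside $(1/2,1)$.

For $f\in\HH$ with $\dot f$ of bounded variation, put
$$
S_f:=\kappa^{-1}\int_0^t\dot f\,\d X+\nu\,\partial_f\Phi(X).
$$
Let $L$ be a continuous linear functional. Differentiating the Cameron--Martin formula for the bounded Lipschitz function $e^{\ii L-\nu\Phi}$, we obtain
\begin{equation}
\E_t\left[S_f\,e^{\ii L(X)}\right]=\ii L(f)\,\E_t\,e^{\ii L(X)}. \label{e:ibp}
\end{equation}

Fix $1/2<\alpha<\alpha'<1$ and take $f$ from Lemma~\ref{lem:kernel}, with $s_1=t^\alpha$ and $s_2=t^{\alpha'}$. Note that $0\le\dot f(u)\le2/u$. We claim that
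\begin{equation}
\E_t\left(\frac{\sigma_t}{\log t}\,S_f-\big(Z_t(\alpha')-Z_t(\alpha)\big)\right)^2\to0. \label{e:score}
\end{equation}
First, Lemma~\ref{lem:bl} with $G=\Omega$ gives $\E_t(\int\dot f\,\d X)^2\le\kappa\|\dot f\|^2=o(t^{-1/2})$. Second, consider the odd function $R(x):=\partial_f\Phi(x)-2H_0(f,x)$. It satisfies
$$
\partial_gR(x)=(H_x-H_0)(f,g)+(H_{-x}-H_0)(f,g).
$$
Restricting $\dot f$ to the intervals $[2^{-i-1}s_2,2^{-i}s_2]$, we write $f$ as a sum of $O(\log t)$ functions to which Proposition~\ref{prop:lin} applies, with some $\delta=\delta(\alpha,\alpha')$. Hence Lemma~\ref{lem:bl} gives $\E_t[R^2;G_r]=o(t^{-1/2})$ for $r=t^{1/4}\log^2t$. On the complement we use $|R(x)|\le C(\log t+\osc x)$, the bound $\E_t(\osc X)^4\le\E(\osc X)^4\le Ct^2$ from (GC), and $\mu_t(G_r^c)\le Ce^{-c\log^2t}$. Altogether $\E_tR^2=o(t^{-1/2})$. By Lemmas~\ref{lem:kernel} and~\ref{lem:var}, it follows that
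$$
\E_t\left(S_f-\frac{2\nu\gamma}{\sqrt t}\,\big(\bar X(s_2)-\bar X(s_1)\big)\right)^2=O(t^{-1/2}).
$$
Since $2\nu\gamma/\sqrt t=\sigma_t^{-2}\log t$, the left-hand side of (\ref{e:score}) is $O(1/\log t)$.

Now fix $1/2<\alpha_0<\ldots<\alpha_k<1$. Let $\Delta_1,\ldots,\Delta_k$ and $\Delta_{k+1},\ldots,\Delta_{2k}$ be the corresponding increments of $Z_t$ and $Z_t^*$, and let $v_j=v_{k+j}=\alpha_j-\alpha_{j-1}$. Put $L=\sum_j\lambda_j\Delta_j$ and $\chi_t(\lambda)=\E_te^{\ii L}$. For $j\le k$ let $f_j$ be the above function for the pair $\alpha_{j-1},\alpha_j$. On $(0,t/2]$ we have $\bar f_j=f_j+O(1)$ and $f_j^*=0$. Therefore
$$
\sigma_tL(f_j)=\lambda_jv_j\log t+O(|\lambda|).
$$
Thus (\ref{e:ibp}) and (\ref{e:score}) give, locally uniformly in $\lambda$,
$$
\frac{\partial\chi_t}{\partial\lambda_j}(\lambda)=-\lambda_jv_j\,\chi_t(\lambda)+o(1).
$$
The same holds for $j>k$, by the invariance of $\mu_t$ under $x\mapsto x^*$. So the gradient of $\chi_t(\lambda)\exp(\frac12\sum v_j\lambda_j^2)$ tends to zero locally uniformly. Hence $\chi_t(\lambda)\to\exp(-\frac12\sum v_j\lambda_j^2)$.
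\end{proof}

\begin{proof}[ of Theorem~\ref{thm:main}]
We have $X(t)/\sigma_t=Z_t(1)+Z_t^*(1)$. This converges in law to $W(1/2)+W'(1/2)$, which is standard normal. All moments are bounded by Lemma~\ref{lem:var} and (M), so they converge as well.
\end{proof}

\section{Convexity of the mean range} \label{sec:conv}

\subsection{Motivation}
For continuous functions $y$ and $f$ on $[0,t]$ let
$$
\varphi_y(f):=\max(y+f)+\max(y-f)-2\max y .
$$
As a function of $f$ this is non-negative, even, convex, and unchanged by adding a constant. We have $\Phi(x)=\E\varphi_Y(x)$ and, more generally,
\begin{equation}
m(z+f)+m(z-f)-2m(z)=\E\varphi_{Y+z}(f). \label{e:second}
\end{equation}
Evaluating the first two maxima at arbitrary points $u$ and $v$, we get
\begin{equation}
\varphi_y(f)\ge|f(u)-f(v)|-(\max y-y(u))-(\max y-y(v)). \label{e:twopoint}
\end{equation}
So a trap whose path is close to its maximum at two times penalizes the increment of the particle between these times. We shall bound the probability of such paths from below, assuming that the particle is already confined. This will imply that the particle is in fact confined more strongly, and Proposition~\ref{prop:conf} will follow by iteration.

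\subsection{Handling a single trap}
In this subsection we fix $0<\ell\le t$ and an integer $n\ge2$. Put
$$
h:=\sqrt{\ell/n},\qquad \beta:=\frac{\nu h^3}{\sqrt{\ell t}},\qquad I_j:=[(j-1)h^2,jh^2],\quad 1\le j\le n,
$$
and
$$
D=D(\ell,n):=\left\{x\in\Omega:\ \osc_{[0,u]}x<h\,(1\vee u/\ell)^{1/5}\text{ for all }u\le t\right\}.
$$
The set $D$ is open, convex, and symmetric. Let $d_{jk}(f)$ be the distance between the intervals $f(I_j)$ and $f(I_k)$. It vanishes if $|j-k|\le1$.

When describing events for $Y$, we measure space in units of $h$ and time in units of $h^2$. Then $I_j=[j-1,j]$, the time horizon is $N=t/h^2$, and every $x\in D$ satisfies
\begin{equation}
|x(u)-x(v)|<b(u):=(1\vee u/n)^{1/5},\qquad v\le n,\ u\le N. \label{e:b}
\end{equation}
For $0\le p\le n$ and $p\le p'\le(n+1)\wedge N$, let $S(p,p')$ be the event that
$$
Y(u)\le Y(p)+2-b(u)\ \text{ for }u\le p,\qquad Y(u)\le Y(p')+2-b(u)\ \text{ for }u\ge p'.
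$$
It is independent of the increments of $Y$ on $[p,p']$. The moving boundary estimate of Uchiyama \cite{uchiyama} gives
$$
\P\left(Y(v)\le2-(2+v)^{1/5}\text{ for all }v\le T\right)\ge c\,(1+T)^{-1/2},\qquad T\ge0.
$$
Since $b=1$ on $[0,p]$ and $b(p'+v)\le(2+v)^{1/5}$, we obtain
\begin{equation}
\P(S(p,p'))\ge\frac{c}{\sqrt{nN}}=\frac{c\,h^2}{\sqrt{\ell t}}. \label{e:shield}
\end{equation}

The first lemma uses paths with two peaks.

\begin{lem} \label{lem:two}
Let $z\in D$, $f\in\Omega$ with $\osc_{[0,\ell]}f\le h$, and $k\le n$. Then
$$
\E\left[\varphi_{Y+z}(f);\ \tau_z\in\operatorname{int}I_k\right]\ge\frac{c\,h}{\sqrt{\ell t}}\,\sum_{j<k}\frac{d_{jk}(f)^2}{(k-j)^{3/2}}.
$$
\end{lem}

\begin{proof}
We work in the units introduced above. For $j\le k-2$ let $E_{jk}$ be the event that $S(j-1,k)$ occurs and
\begin{itemize}
\item[(i)] $|Y(i)-Y(i-1)|\le1$ and $\max_{I_i}Y-Y(i)\in[20,21]$ for $i=j$ and $i=k$;
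\item[(ii)] $Y(u)\le Y(j)+10$ for $u\in[j,k-1]$;
\item[(iii)] $0<\max_{I_k}(Y+z)-\max_{I_j}(Y+z)\le d_{jk}(f)/2$.
\end{itemize}
The difference in (iii) equals $\zeta+\zeta'$, where $\zeta=Y(k-1)-Y(j)$ and $\zeta'$ depends only on the increments of $Y$ on $I_j$ and on $I_k$. Under (i) we have $|\zeta'|\le3$. Given these increments, (iii) thus confines $\zeta$ to a subinterval of $[-4,4]$ of length $d_{jk}(f)/2$. By the reflection principle, the density of $\zeta$ on the event (ii) is at least $c(k-j)^{-3/2}$ on $[-4,4]$. Together with (\ref{e:shield}), this gives
$$
\P(E_{jk})\ge c\,(nN)^{-1/2}(k-j)^{-3/2}\,d_{jk}(f).
$$

On $E_{jk}$, it follows from (\ref{e:b}) that $Y+z\le(Y+z)(j)+11$ outside the interiors of $I_j$ and $I_k$, whereas $\max_{I_j}(Y+z)\ge(Y+z)(j)+19$. Hence $\tau_z\in\operatorname{int}I_k$, and $I_j,I_k$ are the only blocks on which $Y+z$ comes within distance $1$ of its maximum. In particular, the events $E_{jk}$ are disjoint. By (\ref{e:twopoint}) and (iii), we have $\varphi_{Y+z}(f)\ge d_{jk}(f)/2$ on $E_{jk}$. We sum over $j$ and return to the original units.
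\end{proof}

The second lemma uses paths with one flat peak.

\begin{lem} \label{lem:one}
For $0<\eta\le1$ and $j\le n$,
$$
\mu_t\left(x\in D,\ \osc_{I_j}x\ge\eta h\right)\le\exp\left(C\eta^{-2}-\beta e^{-C/\eta^2}\right).
$$
\end{lem}

\begin{proof}
In the rescaled units let $[p,p']=[j-2,j+1]\cap[0,N]$. Let $E$ be the event that $S(p,p')$ occurs and
$$
|Y(u)-Y(j)+3\operatorname{dist}(u,I_j)|\le\eta/8,\qquad u\in[p,p'].
$$
Let $K$ be the set of paths with $\osc_{[p,p']}x\le\eta/8$. By (\ref{e:shield}), the small deviation estimate for Brownian motion, and the Cameron--Martin formula,
\begin{equation}
\P(E)\ge e^{-C/\eta^2}h^2/\sqrt{\ell t},\qquad\P(X\in K)\ge e^{-C/\eta^2}. \label{e:EK}
\end{equation}
On $E$ we have $\max Y-\min_{I_j}Y\le\eta/4$, and $Y(u)\le\max Y-b(u)$ for $u\notin[p,p']$. The first property and (\ref{e:twopoint}) show that $\varphi_Y(x)\ge\eta/2$ whenever $\osc_{I_j}x\ge\eta$. The second property and (\ref{e:b}) show that $\max(Y\pm(x-x(j)))\le\max Y+\eta/8$ for $x\in D\cap K$, so that $\varphi_Y(x)\le\eta/4$ for these $x$.

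We return to the original units and write $\Phi=\Phi_1+\Phi_2$, where
$$
\Phi_1(x):=\E\left[\varphi_Y(x)\wedge\tfrac{\eta h}2;E\right],\qquad
\Phi_2(x):=\E\left[(\varphi_Y(x)-\tfrac{\eta h}2)_+;E\right]+\E[\varphi_Y(x);E^c].
$$
We have seen that $\Phi_1=\eta h\P(E)/2$ on the event in the assertion, and that $\Phi_1\le\eta h\P(E)/4$ on $D\cap K$. The function $\Phi_2$ is even and convex. Restricting the denominator in (\ref{e:gibbs}) to $D\cap K$ and using (GC), we bound the probability in question by
$$
e^{-\nu\eta h\P(E)/4}\ \frac{\E[e^{-\nu\Phi_2(X)};X\in D]}{\E[e^{-\nu\Phi_2(X)};X\in D\cap K]}\le\frac{e^{-\nu\eta h\P(E)/4}}{\P(X\in K)}.
$$
Now insert (\ref{e:EK}).
\end{proof}

Together, the two lemmas show that a path in $D$ is very likely to lie far inside $D$.

\begin{lem} \label{lem:step}
There is a constant $\beta_0\ge1$ such that, if $\beta\ge\beta_0$ and $n\le\beta^6$, then
$$
\mu_t\left(x\in D,\ \osc_{[0,\ell]}x\ge h/10\right)\le e^{-\sqrt\beta}.
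$$
\end{lem}

\begin{proof}
Let $\eta=(\log\beta)^{-1/3}$ and $D'=\{x\in D:\osc_{I_j}x<\eta h\text{ for all }j\}$. For large $\beta$, Lemma~\ref{lem:one} gives $\mu_t(D\setminus D')\le n\exp(-\beta^{2/3})$.

Put $Q(f):=\sum_{j<k}(k-j)^{-3/2}d_{jk}(f)^2$. We claim that
\begin{equation}
\osc_{[0,\ell]}f\le C\sqrt{Q(f)}+C\eta h\log\log\beta,\qquad f\in D'. \label{e:chain}
\end{equation}
For a set $J\subseteq\{1,\ldots,n\}$ of consecutive integers, let $f_J$ be the mean of $f(jh^2)$, $j\in J$. If $J\subseteq J'$ and $|J'|\le|J|^{3/2}$, then
$$
|f_J-f_{J'}|\le2\eta h+\Big(\frac1{|J||J'|}\sum_{j\in J,\,k\in J'}d_{jk}(f)^2\Big)^{1/2}
\le2\eta h+\sqrt{2Q(f)}\ |J|^{-1/8}.
$$
Given $u\in I_j$, choose nested sets $J_0\subseteq J_1\subseteq\ldots$ with $j\in J_0$, $|J_0|=4\wedge n$, and $|J_{i+1}|=\lfloor|J_i|^{3/2}\rfloor\wedge n$. We have $|f(u)-f_{J_0}|\le4\eta h$, and the full index set is reached after at most $C\log\log\beta$ steps. Summing the last display over these steps proves (\ref{e:chain}).

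For $0\le i,j\le n$ consider the convex set $\Gamma=\{x\in D':x(ih^2)-x(jh^2)>h/20\}$. Let $x\in\Gamma$ and $y\in-\Gamma$. Then $z=(x+y)/2$ belongs to $D$, and $f=(x-y)/2$ belongs to $\Gamma$. Since $\eta\log\log\beta\to0$, (\ref{e:chain}) gives $Q(f)\ge ch^2$ for large $\beta$. By (\ref{e:second}) and Lemma~\ref{lem:two},
$$
\nu\left(\Phi(x)+\Phi(y)-2\Phi(z)\right)\ge\nu\,\E\varphi_{Y+z}(f)\ge2c_1\beta
$$
with a constant $c_1>0$. We apply (PL) to $F_0=e^{-\nu\Phi}\ind_\Gamma$, $F_1=e^{-\nu\Phi}\ind_{-\Gamma}$, and $F=e^{-\nu\Phi-c_1\beta}$. By symmetry, the result is $\mu_t(\Gamma)\le e^{-c_1\beta}$.

If $\eta<1/40$, every $x\in D'$ with $\osc_{[0,\ell]}x\ge h/10$ belongs to one of the sets $\Gamma$. So the probability in question is at most $n\exp(-\beta^{2/3})+(n+1)^2e^{-c_1\beta}$, which is smaller than $e^{-\sqrt\beta}$ for large $\beta$.
\end{proof}

\subsection{Proofs of Propositions~\ref{prop:conf} and~\ref{prop:poinc}}
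Let $r\le\sqrt t/2$. With every dyadic $\ell\ge4r^2$ we associate the largest even integer $n\le(\ell/r^2)^{3/5}=\ell/\psi_r(\ell)^2$. Then $n\ge2$, and the quantities of the previous subsection satisfy
\begin{equation}
\psi_r(\ell)\le h\le\sqrt2\,\psi_r(\ell),\qquad G_r\subseteq D(\ell,n),\qquad
\beta\ge\frac{\nu r^2}{\sqrt t}\left(\frac\ell{r^2}\right)^{1/10}. \label{e:choice}
\end{equation}

\begin{proof}[ of Proposition~\ref{prop:conf}]
We may assume that $\nu r^2/\sqrt t\ge\beta_0$, since otherwise it suffices to enlarge $C$. Then $\beta\ge\beta_0$ and $n\le\beta^6$ for all $\ell$ as above.

Let $x\in G_r\setminus G_{r/2}$. Then $\osc_{[0,u]}x\ge\psi_{r/2}(u)\ge\psi_r(u)/2$ for some $u\le t$. Let $\ell$ be the smallest dyadic number with $\ell\ge u\vee4r^2$. We have $\psi_r(\ell)\le2\psi_r(u)$, and therefore $\osc_{[0,\ell]}x\ge h/10$. Lemma~\ref{lem:step} and (\ref{e:choice}) give
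$$
\mu_t(G_r\setminus G_{r/2})\le\sum_\ell\exp\left(-\sqrt\nu\,rt^{-1/4}(\ell/r^2)^{1/20}\right)\le C\exp\left(-\sqrt\nu\,rt^{-1/4}\right).
$$
We apply this to $2r,4r,\ldots,r'$, where $r'=2^ir\in(\sqrt t/4,\sqrt t/2]$, and sum up.

It remains to bound $\mu_t(G_{r'}^c)$. If $x\notin G_{r'}$, then $\osc x\ge\sqrt t/4$, and (\ref{e:twopoint}) gives
$$
\Phi(x)\ge\E\,(\sqrt t/4-2\osc Y)_+=c\sqrt t .
$$
On the other hand, the Laplace transform of the Brownian range satisfies $\E\exp(-\lambda\osc_{[0,1]}Y)\ge\exp(-C\lambda^{2/3})$ for large $\lambda$, by Lemma~9 in \cite{al}. So $\E e^{-\nu\Phi(X)}\ge\E e^{-\nu\osc X}\ge\exp(-Ct^{1/3})$. Hence $\mu_t(G_{r'}^c)\le e^{-c\sqrt t}$.
\end{proof}

\begin{proof}[ of Proposition~\ref{prop:poinc}]
For dyadic $\ell\ge4r^2$ put $Q_\ell:=n^{-2}\sum_{j\le n/2<k}d_{jk}(g)^2$. We apply Lemma~\ref{lem:two} to $z=x$ and $f=\eps g$ with small $\eps>0$, and we sum over $k>n/2$. As $h/\sqrt\ell=n^{-1/2}$, we get
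$$
\E\left[\varphi_{Y+x}(\eps g);\ \ell/2<\tau_x<\ell\right]\ge c\,\eps^2\,Q_\ell/\sqrt t .
$$
The events on the left are disjoint for different $\ell$. We sum over these finitely many $\ell$, use (\ref{e:second}), and let $\eps\to0$. This gives $\sum_\ell Q_\ell\le C\sqrt t\,H_x(g,g)$.

Now $V_\ell(g)$ does not exceed the mean of $(g(u)-g(v))^2$ over $0\le u\le\ell/2\le v\le\ell$. For $u\in I_j$ and $v\in I_k$ we have $|g(u)-g(v)|\le d_{jk}(g)+\osc_{I_j}g+\osc_{I_k}g$. Moreover, $\sum_j(\osc_{I_j}g)^2\le h^2\|\dot g\|^2$. Therefore
$$
V_\ell(g)\le CQ_\ell+C\,\frac{h^4}\ell\,\|\dot g\|^2\le CQ_\ell+Cr^2(\ell/r^2)^{-1/5}\|\dot g\|^2 .
$$
For $\ell<4r^2$ we simply use $V_\ell(g)\le\ell\|\dot g\|^2$. Summation yields $V(g)\le C\sqrt t\,H_x(g,g)+Cr^2\|\dot g\|^2$, and $\sqrt t\le r^2$ by assumption.
\end{proof}

\section{The quadratic approximation} \label{sec:lin}

In this section we write $F_T(v):=\P(\max_{[0,T]}Y\le v)$. For $T>0$ this function vanishes for $v\le0$ and has derivative $\sqrt{2/(\pi T)}\,e^{-v^2/(2T)}\le T^{-1/2}$ for $v>0$.

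\subsection{The particle at rest}

\begin{proof}[ of Lemma~\ref{lem:kernel}]
Let $K(a,\cdot)$ be the kernel of the projection of $\ind\{\tau_0>a\}$ onto the first Wiener chaos of $Y$. Since $g(\tau_0)=\int_0^t\dot g(a)\ind\{\tau_0>a\}\,\d a$, formula (\ref{e:hess}) reads
$$
H_0(f,g)=\int_0^t\!\!\int_0^t\dot g(a)\dot f(b)K(a,b)\,\d a\,\d b,\qquad f,g\in\HH.
$$
As $H_0$ is symmetric, so is $K$, and it is enough to consider $a<b$.

Let $\tau^b$ be the maximum point of $Y$ on $[0,b]$. For $b\ge a$,
$$
\P\left(\tau_0\le a\,\middle|\,Y(u),u\le b\right)=\ind\{\tau^b\le a\}\,F_{t-b}\Big(\max_{[0,a]}Y-Y(b)\Big).
$$
It\^o's formula for this martingale gives $K(a,b)=\E[F'_{t-b}(Y(\tau^b)-Y(b));\tau^b\le a]$. By L\'evy's classical results, $\tau^b$ has density $\pi^{-1}(u(b-u))^{-1/2}$, and given $\tau^b=u$ the variable $(Y(\tau^b)-Y(b))^2$ is exponential with mean $2(b-u)$. Hence
$$
K(a,b)=\frac{\sqrt{2(t-b)}}{\pi^{3/2}}\int_0^a\frac{\d u}{(t-u)\sqrt{u(b-u)}}
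=\frac{2\sqrt2}{\pi^{3/2}\sqrt t}\,\arcsin\sqrt{\frac{a(t-b)}{b(t-a)}} .
$$
The second equality is checked by differentiation in $a$. In other words, $K(a,b)=\gamma t^{-1/2}q(\theta(a)-\theta(b))$. For the function $f$ of the lemma we thus have
$$
H_0(f,g)=\frac\gamma{\sqrt t}\int_0^t\dot g(a)\int_{\theta(s_1)}^{\theta(s_2)}q(\theta(a)-w)\,\d w\,\d a .
$$
The inner integral vanishes as $a\to0$ and as $a\to t$. Integration by parts gives the assertion for $g\in\HH$, and both sides are continuous on $\Omega$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:lin}}
We may assume that $\cH_x(g)=1$. Then $\|\dot g\|^2\le\kappa$, and so $|g(u)|\le\sqrt{\kappa u}$. By Proposition~\ref{prop:poinc} and (\ref{e:means}) with $u=1$,
\begin{equation}
\int_0^\ell g^2=\ell\left(V_\ell(g)+\bar g(\ell)^2\right)\lessapprox\ell\sqrt t,\qquad 1\le\ell\le t. \label{e:gl2}
\end{equation}
Let $\xi:=\int\dot f\,\d Y$. By (\ref{e:hess}), we have to compare $\E[\xi g(\tau_x)]$ with $\E[\xi g(\tau_0)]$. We have $|\xi|\le s^{-1/2}\log t$ outside an event whose probability decays faster than any power of $t$. We omit the contribution of this event, as well as other error terms of order $t^{-10}$. This does no harm, since $|g|\le\sqrt{\kappa t}$ and all sums below have at most $t$ terms.

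We shall need one estimate for curved boundaries. Let $s\le\ell\le t$, $b\le\ell$, and $h:=\psi_r(\ell)$. Note that
\begin{equation}
h\lessapprox t^{1/4}(\ell/\sqrt t)^{1/5}. \label{e:h}
\end{equation}
Define
$$
F^\pm(v):=\P\left(Y(u)-Y(b)\le v\pm\psi_r(u\vee\ell)\text{ for all }u\in[b,t]\right).
$$
The function $\psi_r(\cdot\vee\ell)-h$ has Cameron--Martin norm at most $h/\sqrt\ell$, and $h/\sqrt\ell\lessapprox t^{-3\delta/10}$. The density that removes this drift is therefore $1+O(h\ell^{-1/2}\log t)$ outside a negligible event. Hence, for all $v\in\R$,
\begin{equation}
|F^\pm(v)-F_{t-b}(v\pm h)|\le C\,\frac{h\log t}{\sqrt\ell}\,F_{t-b}(v\pm h)+t^{-10}. \label{e:curved}
\end{equation}

Choose a dyadic $T\in[st^{\delta/30},2st^{\delta/30}]$. Then $4s\le T\le t/2$. We treat the maxima before and after $T$ separately.

\paragraph{Maxima before $T$.}
Let $\Lambda:=T/\sqrt t\ge t^\delta$ and $h:=\psi_r(T)$. We divide $[0,T]$ into $n$ blocks of equal length $d$, where $d$ is within a factor $2$ of $\sqrt t\,\Lambda^{7/15}$. By (\ref{e:h}),
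\begin{equation}
\frac h{\sqrt d}+\frac d{t^{1/4}\sqrt T}\lessapprox\Lambda^{-1/30}\le t^{-\delta/30}. \label{e:d}
\end{equation}
For the $j$-th block $I=[a,b]$ let
$$
E_j^\pm:=\Big\{Y(u)\le\max_IY\pm\psi_r(u\vee T)\text{ for all }u\in[0,t]\setminus I\Big\}.
$$
For every $z\in G_r$, in particular for $z=x$ and $z=0$, we have $E_j^-\subseteq\{\tau_z\in I\}\subseteq E_j^+$. This holds however the common endpoints are assigned to the blocks.

Put $U:=\max_IY-Y(a)$ and $U':=\max_IY-Y(b)$, so that $\E U^2=\E U'^2=d$. By the independence of increments,
$$
\P(E_j^\pm)=\E\left[F_a(U\pm h)\,F^\pm(U')\right],
$$
where $\ell=T$, and the first factor is absent for $j=1$. We use (\ref{e:curved}), the Lipschitz bounds for $F_a$ and $F_{t-b}$, and the relations $a=(j-1)d$, $t-b\ge t/2$, and $h^2\le d\le T$. They give
$$
\P(E_j^+)\lessapprox\frac{\sqrt d}{\sqrt{jt}},\qquad \P(E_j^+)-\P(E_j^-)\lessapprox\frac h{\sqrt{jt}}.
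$$
Let $g_j$ and $o_j$ be the mean and the oscillation of $g$ on the $j$-th block. We have $\sum g_j^2\lessapprox n\sqrt t$ by (\ref{e:gl2}), and $\sum o_j^2\le\kappa d$. Since $\sum_{j\le n}1/j\lessapprox1$, the Cauchy--Schwarz inequality yields
\begin{eqnarray*}
&&\left|\E[\xi g(\tau_x);\tau_x\le T]-\E[\xi g(\tau_0);\tau_0\le T]\right|
\\
&\lessapprox&\frac1{\sqrt s}\sum_{j=1}^n\left(|g_j|\,\P(E_j^+\setminus E_j^-)+o_j\,\P(E_j^+)\right)
\ \lessapprox\ \frac{h\sqrt n\,t^{1/4}+d}{\sqrt{st}}
\\
&=&t^{-1/4}\sqrt{\frac Ts}\left(\frac h{\sqrt d}+\frac d{t^{1/4}\sqrt T}\right)
\ \lessapprox\ t^{-1/4-\delta/60},
\end{eqnarray*}
where the last step uses (\ref{e:d}).

\paragraph{Maxima after $T$.}
Here no comparison is needed. We show that, for each $z\in G_r$,
\begin{equation}
|\E[\xi g(\tau_z);\tau_z>T]|\lessapprox t^{-1/4-\delta/60}. \label{e:far}
\end{equation}
Let $\tau'$ be the maximum point of $Y+z$ on $[s,t]$. It depends only on the increments of $Y$ after time $s$, so it is independent of the centered variable $\xi$. Furthermore, $\tau'=\tau_z$ unless $\tau_z<s$. Hence
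\begin{equation}
\E[\xi g(\tau_z);\tau_z>T]=-\E[\xi g(\tau');\tau'>T,\ \tau_z<s]. \label{e:cancel}
\end{equation}

Fix a dyadic $\ell>T$ and let $h:=\psi_r(\ell)$. We divide $[\ell/2,\ell]$ into blocks of equal length between $h^2$ and $2h^2$. For such a block $I=[a,b]$ define $U,U'$ as before, and let $U_0:=\max_{[0,s]}Y-Y(s)$. On the event $\{\tau'\in I,\tau_z<s\}$ we have
$$
Y(u)\le\max_IY+\psi_r(u\vee\ell)\ \text{ for all }u\ge s,\qquad\max_IY\le Y(s)+U_0+h .
$$
So the Brownian motion $Y(a-v)-Y(a)$, $0\le v\le a-s$, stays below the level $U+h$ and ends within distance $U_0+2h$ of it. It is independent of $(U_0,U,U')$, and $a-s\ge\ell/4$. By the reflection principle, the conditional probability of this is at most $C(U+h)(U_0+2h)^2\ell^{-3/2}$. The increments after $b$ contribute the further factor $F^+(U')$. By (\ref{e:curved}), it is at most $C\min(1,(U'+h)/\sqrt{t-b})$. Taking expectations, we get
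$$
\P(\tau'\in I,\ \tau_z<s)\le C\,\frac{h^2(s+h^2)}{\ell^{3/2}\sqrt{t-a}}.
$$
By (\ref{e:h}) we have $h^4\lessapprox\ell\sqrt t$. Using (\ref{e:gl2}), we find
$$
\sum_Ih^2\max_Ig^2\le C\int_0^\ell g^2+Ch^4\lessapprox\ell\sqrt t,\qquad
\sum_{I=[a,b]}\frac{h^2}{t-a}\lessapprox\frac\ell t .
$$
By the Cauchy--Schwarz inequality, the contribution of $\tau'\in[\ell/2,\ell]$ to (\ref{e:cancel}) is therefore
$$
\lessapprox\frac1{\sqrt s}\cdot\frac{s+h^2}{\ell^{3/2}}\cdot\ell\,t^{-1/4}
=t^{-1/4}\left(\sqrt{\frac s\ell}+\frac{h^2}{\sqrt{s\ell}}\right)
\lessapprox t^{-1/4}\left(t^{-\delta/60}+t^{-\delta/2}\right).
$$
There are $O(\log t)$ values of $\ell$. This proves (\ref{e:far}) and thus Proposition~\ref{prop:lin}. \hspace*{\fill}$\square$

\section{Concluding remarks and open questions} \label{sec:remarks}

\paragraph{1) The effective exponent.} The slope of $\log\sigma_t$ against $\log t$ is $1/4+1/(2\log t)$, which is still about $0.30$ at $t=10^4$. This may explain the values above $1/4$ suggested by simulations. We expect the next term in the expansion of (\ref{e:msd}) to be of order $\sqrt t$ and to depend on $\kappa$, but we have not proved this.

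\paragraph{2) The confinement estimate.} Proposition~\ref{prop:conf} is only an a priori bound, and the exponent $1/5$ in $\psi_r$ was chosen for convenience. The comparison in (\ref{e:d}) needs an exponent below $1/4$. On the whole interval $[0,t]$ this means a maximal displacement below $t^{3/8}$, so the bounds of \cite{ads} and \cite{oz} would not have been sufficient.

\paragraph{3) Random walks and soft traps.} We used that $X$ is Gaussian and that the starting points of the traps which reach the particle form an interval. The second property fails for paths with jumps, as it does for the iterated processes in \cite{al}, and also for killing at a finite rate. Our results therefore do not cover the lattice models of \cite{ads}. As $\sigma_t$ involves neither $\kappa$ nor $\varrho$, we conjecture that Theorem~\ref{thm:main} holds for them with the same constant, provided the traps have unit variance per unit time.

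\begin{thebibliography}{99}

\bibitem{abb} L.~Anton, R.~A.~Blythe, and A.~J.~Bray, Spatial fluctuations of a surviving particle in the trapping reaction, \emph{J. Phys. A} \textbf{38} (2005); arXiv:cond-mat/0408584.

\bibitem{ads} S.~Athreya, A.~Drewitz, and R.~Sun, Subdiffusivity of a random walk among a Poisson system of moving traps on $\mathbb Z$, \emph{Math. Phys. Anal. Geom.} \textbf{20} (2017); arXiv:1603.01709.

\bibitem{survey} S.~Athreya, A.~Drewitz, and R.~Sun, Random walk among mobile/immobile traps: a short review, in: \emph{Sojourns in Probability Theory and Statistical Physics III}, Springer, 2019, 1--22.

\bibitem{ads24} S.~Athreya, A.~Drewitz, and R.~Sun, An invariance principle for a random walk among moving traps via thermodynamic formalism, arXiv:2401.10179.

\bibitem{al} F.~Aurzada and M.~Lifshits, On the small deviation problem for some iterated processes, arXiv:0806.2559 (version of June 2008).

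\bibitem{borell} C.~Borell, Convex measures on locally convex spaces, \emph{Ark. Mat.} \textbf{12} (1974), 239--252.

\bibitem{bl} H.~J.~Brascamp and E.~H.~Lieb, On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation, \emph{J. Funct. Anal.} \textbf{22} (1976), 366--389.

\bibitem{brayblythe} A.~J.~Bray and R.~A.~Blythe, Exact asymptotics for one-dimensional diffusion with mobile traps, \emph{Phys. Rev. Lett.} \textbf{89} (2002), 150601.

\bibitem{bmb} A.~J.~Bray, S.~N.~Majumdar, and R.~A.~Blythe, Formal solution of a class of reaction-diffusion models: reduction to a single-particle problem, \emph{Phys. Rev. E} \textbf{67} (2003), 060102.

\bibitem{dgrs} A.~Drewitz, J.~G\"artner, A.~F.~Ram\'irez, and R.~Sun, Survival probability of a random walk among a Poisson system of moving traps, in: \emph{Probability in Complex Physical Systems}, Springer, 2012, 119--158.

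\bibitem{mp} A.~Magazinov and R.~Peled, Concentration inequalities for log-concave distributions with applications to random surface fluctuations, \emph{Ann. Probab.} \textbf{50} (2022), 735--770.

\bibitem{mg} V.~Mehra and P.~Grassberger, Trapping reaction with mobile traps, \emph{Phys. Rev. E} \textbf{65} (2002), 050101.

\bibitem{ns} A.~Naddaf and T.~Spencer, On homogenization and scaling limit of some gradient perturbations of a massless free field, \emph{Comm. Math. Phys.} \textbf{183} (1997), 55--84.

\bibitem{oz} M.~\"Oz, Subdiffusivity of Brownian motion among a Poissonian field of moving traps, \emph{ALEA Lat. Am. J. Probab. Math. Stat.} \textbf{16} (2019), 33--47.

\bibitem{psss} Y.~Peres, A.~Sinclair, P.~Sousi, and A.~Stauffer, Mobile geometric graphs: detection, coverage and percolation, \emph{Probab. Theory Related Fields} \textbf{156} (2013), 273--305.

\bibitem{royen} T.~Royen, A simple proof of the Gaussian correlation conjecture extended to some multivariate gamma distributions, \emph{Far East J. Theor. Stat.} \textbf{48} (2014), 139--145.

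\bibitem{sellke} M.~Sellke, Almost quartic lower bound for the Fr\"ohlich polaron's effective mass via Gaussian domination, \emph{Duke Math. J.} \textbf{173} (2024).

\bibitem{uchiyama} K.~Uchiyama, Brownian first exit from and sojourn over one sided moving boundary and application, \emph{Z. Wahrsch. Verw. Gebiete} \textbf{54} (1980), 75--116.

\end{thebibliography}
\end{document}
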